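\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Hess}{Hess}

\title[Frame flows on cusped manifolds]{Ergodicity of frame flows on cusped manifolds with arbitrary pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a finite-volume manifold of dimension $n \geq 4$ whose sectional curvature lies between two negative constants and has bounded derivative. We prove that the frame flow of $M$ is ergodic and mixing as soon as $\pi_1(M)$ contains $\Z^{n-1}$, that is, as soon as one cusp is virtually abelian. There is no condition on the ratio of the curvature bounds, and the even dimensions and dimension $7$ are included. The theorem follows from a local criterion, also valid on closed manifolds: Brin's transitivity group equals $\SO(n-1)$ whenever a single large ball is almost symmetric under the half-turn about a geodesic.
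\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a smooth complete connected oriented Riemannian manifold of dimension $n \geq 4$, with sectional curvature
\begin{equation}
\label{equation:curvature}
-b^2 \leq K \leq -1
\end{equation}
for some $b \geq 1$. Denote by $(\varphi_t)_{t \in \R}$ the geodesic flow on the unit tangent bundle $SM$, and by $FM$ the bundle of oriented orthonormal frames. The \emph{frame flow} $(\Phi_t)_{t \in \R}$ moves a frame by parallel transport along the geodesic tangent to its first vector. It is an isometric extension of $(\varphi_t)_{t \in \R}$ to the principal $\SO(n-1)$-bundle $FM \to SM$. Every $\varphi_t$-invariant measure $m$ lifts to a $\Phi_t$-invariant measure $m^F$ whose conditionals on the fibers are Haar measures. Unless another measure is specified, $m$ is the Liouville measure.

The ergodicity of this extension is governed by a closed subgroup $H \leqslant \SO(n-1)$, Brin's \emph{transitivity group} \cite{Brin-75, Lefeuvre-23}. For closed $M$, Brin and Gromov \cite{Brin-Gromov-80} showed by a topological argument that $H = \SO(n-1)$ when $n$ is odd and different from $7$. In even dimensions, Kähler metrics have a smaller group. Brin conjectured that the frame flow is ergodic when $b<2$ and, more ambitiously, that special holonomy is the only obstruction, whatever the value of $b$ \cite[Conjectures 2.6 and 2.9]{Brin-82}. The first conjecture was recently proved by Zhang and Zhang \cite{Zhang-Zhang-26}. The second is open.

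We show that one cusp with abelian fundamental group removes the need for any pinching condition.

\begin{theorem}
\label{theorem:main}
Assume that $M$ satisfies \eqref{equation:curvature} for some $b \geq 1$, has finite volume, and that $\nabla R$ is bounded, $R$ being the curvature tensor. If $\pi_1(M)$ contains a subgroup isomorphic to $\Z^{n-1}$, then the frame flow is ergodic and mixing.
\end{theorem}

This is a consequence of a more precise statement, which needs neither finite volume nor a bound on $\nabla R$. Let $X$ be the universal cover of $M$. For $o \in X$ and a unit vector $\nu \in T_oX$, let $S$ be the linear map of $T_oX$ equal to $+1$ on $\nu$ and to $-1$ on $\nu^\perp$. The \emph{half-turn} about $\nu$ is the diffeomorphism $s := \exp_o \circ \, S \circ \exp_o^{-1}$ of $X$. We say that $\nu$ is \emph{$\eps$-symmetric} if
\begin{equation}
\label{equation:symmetric}
\forall p,q \in B(o,1/\eps), \qquad |d(sp,sq) - d(p,q)| \leq \eps.
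\end{equation}
A flow-invariant measure on $SM$ will be called a \emph{quasi-product} if its lift to $SX$ is equivalent, in Hopf's coordinates, to $\mu_- \otimes \mu_+ \otimes \dd t$, where $\mu_\pm$ are finite Borel measures of full support on the sphere at infinity $\partial X$.

\begin{theorem}
\label{theorem:precise}
Assume only \eqref{equation:curvature}. Then:
\begin{enumerate}[(a)]
\item \emph{Local criterion:} There is $\eps = \eps(n,b) > 0$ such that $H = \SO(n-1)$ whenever $X$ has an $\eps$-symmetric unit vector.
\item \emph{Cusps:} If $\pi_1(M)$ contains $\Z^{n-1}$, then $X$ has an $\eps$-symmetric unit vector for every $\eps > 0$.
\item \emph{Mixing:} If $H = \SO(n-1)$, then the frame flow is mixing with respect to $m^F$ for every quasi-product probability measure $m$.
\end{enumerate}
\end{theorem}

A few comments on these statements are in order.

(1) The hypothesis on $\pi_1(M)$ is topological. For instance, if $M$ is homotopy equivalent to a non-compact real hyperbolic $n$-manifold of finite volume, Theorem \ref{theorem:main} applies to \emph{every} finite-volume metric on $M$ with the stated curvature bounds. The metric is not assumed to be asymptotically hyperbolic, nor to converge to any model in the cusp.

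(2) The hypothesis cannot be replaced by non-compactness. Finite-volume complex hyperbolic manifolds have cusps of Heisenberg type, and their frame flow is not ergodic. On the other hand, if $b<2$, then nilpotent subgroups of $\pi_1(M)$ are abelian \cite{Belegradek-Kapovitch-05}, so the hypothesis holds for every non-compact $M$ of finite volume.

(3) When the limit set of $\pi_1(M)$ is all of $\partial X$, the Gibbs measures of \cite{PPS-15} are quasi-products by construction. Hence, in Theorem \ref{theorem:main}, the frame flow is also mixing for the lift of any finite Gibbs measure, and in particular of the measure of maximal entropy when it exists.

(4) Part (a) applies to closed manifolds as well. It gives ergodicity, for example, when $X$ has an isometric involution whose fixed set is a geodesic, since this involution is then a half-turn. On a closed manifold, ergodicity implies exponential mixing by a theorem of Wu \cite{Wu-26}.

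(5) We do not prove Brin's holonomy conjecture for closed manifolds, and Theorem \ref{theorem:main} says nothing about manifolds none of whose cusps is virtually abelian. \\

Let us place these results in the literature. In even dimensions and in dimension $7$, Brin and Karcher \cite{Brin-Karcher-84} and Burns and Pollicott \cite{Burns-Pollicott-03} proved ergodicity on closed manifolds with $b$ close to $1$, by comparing holonomies with those of hyperbolic space. Ceki\'c, Lefeuvre, Moroianu and Semmelmann \cite{CLMS-24} introduced a different method, which applies a twisted Pestov identity to the flow-invariant tensors provided by \cite{Lefeuvre-23}. This is the method carried to the threshold $b<2$ in \cite{Zhang-Zhang-26}. In all these works an error term is absorbed thanks to the pinching. For non-compact quotients of rank one symmetric spaces, mixing of the natural frame flow is due to Winter \cite{Winter-15}; see \cite{Li-Pan-Sarkar} for the exponential rate on geometrically finite real hyperbolic manifolds.

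Our argument replaces the comparison with hyperbolic space by a symmetry. In hyperbolic space, the holonomy of an ideal triangle acts as a reflection on the normal space at a vertex. We observe that this persists in variable curvature for triangles that are invariant under a half-turn. The axis of the reflection can no longer be computed. However, it depends on the triangle through an odd map of $\mathbb{S}^{n-2}$, so every axis occurs by Borsuk's theorem. In an abelian cusp, the required half-turn comes from the automorphism $\lambda \mapsto \lambda^{-1}$ of $\Z^{n-1}$.

Three ingredients are borrowed. The idea that a collapsing cusp has a large approximate symmetry group belongs to collapsing theory, see \cite{Belegradek-Kapovitch-06}; we need only an elementary instance of it, proved below. Recovering parallel transport from distances, as in Lemma \ref{lemma:stability}, is a variant of Schild's ladder. The proof of part (c) follows Babillot \cite{Babillot-02}, Coud\`ene \cite{Coudene-07} and Winter \cite{Winter-15}. \\

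\noindent \textbf{Notations:} We write $P_{xy} : T_xX \to T_yX$ for parallel transport along the segment $[x,y]$, $\log_x := \exp_x^{-1}$, and $\angle_x(y,z)$ for the angle at $x$ between $[x,y]$ and $[x,z]$. Linear maps are measured in operator norm. For a unit vector $u$, $r_u$ is the orthogonal reflection with $r_u u = -u$. Constants $C$, and those implicit in $O(\cdot)$, depend only on $n$ and $b$. We use the standard comparison theorems and convexity properties of $X$ freely, see \cite{BGS-85}.

\section{Preliminaries}

\subsection{Parallel transport through infinity}

By \eqref{equation:curvature} and polarization, there is $\kappa = \kappa(b)$ such that $\|R(u,w)\| \leq \kappa |u \wedge w|$ for all tangent vectors $u,w$.

\begin{lemma}
\label{lemma:triangle}
For distinct points $p,z,z' \in X$,
\begin{equation}
\label{equation:triangle}
\|P_{zz'} P_{pz} - P_{pz'}\| \leq \kappa \min \left\{ d(z,z'), \ \pi - \angle_z(p,z') \right\}.
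\end{equation}
Moreover, if $\angle_z(p,z') = \pi/2$, then $\angle_{z'}(p,z) \leq 2e^{-d(z,z')}$.
\end{lemma}

\begin{proof}
We may assume that the three points do not lie on one geodesic. Parametrize $[z,z']$ by arclength as $z(\tau)$, $0 \leq \tau \leq L$. Let $\theta(\tau)$ be the angle between $\dot{z}(\tau)$ and the gradient of $d_p := d(p,\cdot)$. Then $\theta(0) = \pi - \angle_z(p,z')$ and $\theta(L) = \angle_{z'}(p,z)$. Hessian comparison gives $(\cos \theta)' = \Hess d_p(\dot{z},\dot{z}) \geq \sin^2\theta$, that is, $\theta' \leq -\sin\theta$. Therefore
\[
\int_0^L \sin \theta \, \dd\tau \leq \min\{L, \theta(0)\}, \qquad \tan(\theta(L)/2) \leq e^{-L} \tan(\theta(0)/2).
\]
The second inequality proves the last claim.

Fix a unit vector $e \in T_pX$ and set $E(\tau) := P_{pz(\tau)}e$. Let $\gamma : [0,l] \to X$ be the segment $[p,z(\tau)]$ with unit speed. Let $J$ be the normal component of the Jacobi field along $\gamma$ that vanishes at $p$ and equals $\dot{z}(\tau)$ at the other end. The variation formula for parallel transport gives $|\nabla_{\dot{z}} E| \leq \int_0^l \|R(\dot\gamma,J)\| \, \dd t$. By Rauch's theorem, $|J(t)| \leq \sin\theta(\tau) \sinh t/\sinh l$. Hence $|\nabla_{\dot{z}} E| \leq \kappa \sin\theta(\tau)$, and \eqref{equation:triangle} follows by integration.
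\end{proof}

For $x,y,z \in X$, set $P^z_{xy} := P_{zy}P_{xz}$. Lemma \ref{lemma:triangle} gives
\begin{equation}
\label{equation:estimates}
\|P^z_{xy} - P_{xy}\| \leq \kappa \, d(x,y), \qquad \|P^z_{xy} - P^{z'}_{xy}\| \leq \kappa \, \angle_{z'}(x,y) \quad \text{for } z' \in [x,z].
\end{equation}
If $d(x,z') = T > d(x,y)$, the last angle is at most $\arcsin(d(x,y)/T)$. The point of $[x,z]$ at distance $T$ from $x$ depends continuously on $x$ and on $z \in X \cup \partial X$. So $P^z_{xy}$ extends continuously to $z \in X \cup \partial X$, and \eqref{equation:estimates} remains true.

Let $\xi \in \partial X$, and let $v_{x\xi}$ be the unit vector at $x$ pointing to $\xi$. The map $P^\xi_{xy}$ is an orientation-preserving isometry, and passing to the limit gives
\[
P^\xi_{yy'} P^\xi_{xy} = P^\xi_{xy'}, \qquad P^\xi_{xy} v_{x\xi} = v_{y\xi}.
\]
If $x$ and $y$ lie on a geodesic ending at $\xi$, then $P^\xi_{xy} = P_{xy}$.

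\subsection{The transitivity group}

Fix $o \in X$ and write $v_\xi := v_{o\xi}$. Let $\beta_\xi(x) := \lim_{z \to \xi} \left( d(o,z) - d(x,z) \right)$ be the Busemann function, with the sign that makes it increase towards $\xi$. For $\eta \neq \xi$ in $\partial X$, choose a point $p$ on the geodesic $(\eta,\xi)$ and set
\[
\tau_{\eta\xi} := P^\xi_{po}P^\eta_{op} \in \SO(T_oX), \qquad \ell(\eta,\xi) := \beta_\eta(p) + \beta_\xi(p).
\]
Both are independent of $p$ and continuous in $(\eta,\xi)$. One has $\tau_{\xi\eta} = \tau_{\eta\xi}^{-1}$ and $\tau_{\eta\xi}v_\eta = -v_\xi$. The function $\ell$ is twice the Gromov product at $o$, so it tends to $+\infty$ as $\eta \to \xi$.

An \emph{even polygon} based at $\xi$ is a sequence $\xi = \xi_0, \xi_1, \dots, \xi_{2k} = \xi$ in $\partial X$ with $\xi_i \neq \xi_{i+1}$. Its \emph{period} and its \emph{holonomy} are
\begin{equation}
\label{equation:polygon}
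t := \sum_{i=0}^{2k-1} (-1)^{i+1} \ell(\xi_i,\xi_{i+1}), \qquad h := \tau_{\xi_{2k-1}\xi_{2k}} \cdots \tau_{\xi_0\xi_1}.
\end{equation}
Since $hv_\xi = v_\xi$, we view $h$ as an element of $\SO(v_\xi^\perp) \simeq \SO(n-1)$. Polygons can be concatenated and reversed, so the pairs $(t,h)$ form a subgroup $G_\xi \leqslant \R \times \SO(v_\xi^\perp)$.

\begin{definition}
The \emph{transitivity group} $H_\xi$ is the closure of the projection of $G_\xi$ to $\SO(v_\xi^\perp)$.
\end{definition}

Replacing $o$ by $o'$ conjugates $G_\xi$ by $P^\xi_{oo'}$. For $\eta \notin \{\xi,\xi'\}$, the map $\tau_{\eta\xi'}\tau_{\xi\eta}$ conjugates $G_\xi$ to $G_{\xi'}$. We thus obtain a subgroup $H \leqslant \SO(n-1)$, well defined up to conjugacy. As the coordinates of \S\ref{ssection:mixing} will show, it is Brin's group of holonomies along loops in $SX$ made of stable, unstable and flow segments.

To recognize the full group, we will use the following standard fact.

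\begin{lemma}
\label{lemma:dense}
There is $\theta_0 = \theta_0(n) > 0$ such that the only closed connected $\theta_0$-dense subgroup of $\SO(n-1)$ is $\SO(n-1)$ itself.
\end{lemma}

\begin{proof}
Otherwise there are proper closed connected subgroups $H_j$ that are $1/j$-dense. Along a subsequence, their Lie algebras $\mathfrak{h}_j$ have constant dimension and converge to a proper subspace $\mathfrak{i} \subset \mathfrak{so}(n-1)$. As $\mathfrak{h}_j$ is $\mathrm{Ad}(H_j)$-invariant, $\mathfrak{i}$ is an ideal. If $\mathfrak{i} = 0$, the groups $H_j$ are trivial, which is absurd. So $n-1 = 4$ and $\mathfrak{so}(4) = \mathfrak{i} \oplus \mathfrak{i}'$, with both factors isomorphic to $\mathfrak{su}(2)$. For large $j$, $\mathfrak{h}_j$ is the graph of a Lie algebra morphism $\mathfrak{i} \to \mathfrak{i}'$, and these morphisms tend to $0$. A non-zero morphism is an isomorphism and preserves the Killing forms. Hence $\mathfrak{h}_j = \mathfrak{i}$ for large $j$, so $H_j$ is a fixed proper subgroup, a contradiction.
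\end{proof}

\subsection{Geometry at small scales}

Rauch's theorem gives, for $\mathbf{a},\mathbf{a}' \in T_xX$ of norm at most $\rho$,
\begin{equation}
\label{equation:rauch}
|\mathbf{a}-\mathbf{a}'| \leq d(\exp_x \mathbf{a}, \exp_x \mathbf{a}') \leq \frac{\sinh b\rho}{b\rho} \, |\mathbf{a}-\mathbf{a}'|.
\end{equation}

\begin{lemma}
\label{lemma:small}
Let $0 < \delta \leq 1$, and let $x,y,q \in X$ have mutual distances at most $4\delta$. Then
\begin{align}
2\langle \log_x y, \log_x q \rangle &= d(x,y)^2 + d(x,q)^2 - d(y,q)^2 + O(\delta^4), \label{equation:gram} \\
P_{xy} \log_x q &= \log_y q - \log_y x + O(\delta^3). \label{equation:ladder}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{equation:rauch}, $d(y,q)^2 = |\log_x y - \log_x q|^2 + O(\delta^4)$, which is \eqref{equation:gram}. Let $\gamma : [0,1] \to X$ be the segment from $x$ to $y$. The vector field $z \mapsto \log_z q$ equals $-\nabla (d_q^2/2)$, and $\Hess (d_q^2/2) = \Id + O(\delta^2)$ along $\gamma$ by comparison. Thus $\nabla_{\dot\gamma} \log_{\gamma} q = -\dot\gamma + O(\delta^3)$. Integrating, and using $\dot\gamma(1) = -\log_y x$, we get \eqref{equation:ladder}.
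\end{proof}

\section{Proof of the Theorems}

\subsection{Half-turns}
\label{ssection:half-turns}

In this paragraph we prove part (a) of Theorem \ref{theorem:precise}. Take the base point $o$ to be the footpoint of $\nu$, and let $\xi \in \partial X$ be such that $v_\xi = \nu$. Let $\Sigma \simeq \mathbb{S}^{n-2}$ be the unit sphere of $\nu^\perp$. For $w \in \Sigma$, let $\eta(w) \in \partial X$ be the endpoint of the ray directed by $w$. We study the continuous map
\[
Q : \Sigma \to \SO(T_oX), \qquad Q(w) := \tau_{\eta(w)\xi}.
\]
It satisfies $Q(w)w = -\nu$. The goal is to show that $Q(-w)$ is close to $SQ(w)S$. We first approximate $Q(w)$ by the holonomy of a finite triangle. For $T \geq 1$, set
\[
y := \exp_o(Tw), \qquad z := \exp_o(T\nu), \qquad Q_T(w) := P_{zo}P_{yz}P_{oy}.
\]

\begin{lemma}
\label{lemma:finite}
For all $w \in \Sigma$, $\|Q(w) - Q_T(w)\| \leq 4\kappa e^{-T}$.
\end{lemma}

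\begin{proof}
We have $Q_T(w) = P^z_{yo}P_{oy}$. The angle at $o$ is a right angle, so \eqref{equation:estimates} and Lemma \ref{lemma:triangle} give
\[
\|P^\xi_{yo} - P^z_{yo}\| \leq \kappa \, \angle_z(o,y) \leq 2\kappa e^{-T}.
\]
Now let $y' := \exp_o(T'w)$ with $T' > T$. For any $z' \neq o$ on the ray $[o,\xi)$, Lemma \ref{lemma:triangle} gives
\[
\|P^{z'}_{y'y}P_{yy'} - \Id\| = \|P_{yy'}P_{z'y} - P_{z'y'}\| \leq \kappa \, \angle_y(o,z') \leq 2\kappa e^{-T}.
\]
Letting $z' \to \xi$, we obtain $\|P^\xi_{y'o}P_{oy'} - P^\xi_{yo}P_{oy}\| \leq 2\kappa e^{-T}$.

It remains to see that $P^\xi_{y'o}P_{oy'} \to Q(w)$ as $T' \to \infty$. Write $\eta := \eta(w)$, and let $p$ be the point of $(\eta,\xi)$ closest to $y'$. Then
\[
P^\xi_{y'o}P_{oy'} = P^\xi_{po} \left( P^\xi_{y'p}P^\eta_{py'} \right) P^\eta_{op}.
\]
By \eqref{equation:estimates}, the middle factor is within $2\kappa \, d(p,y')$ of the identity. This distance tends to $0$ because the two geodesics are asymptotic.
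\end{proof}

Condition \eqref{equation:symmetric} controls only distances, and not the derivatives of $s$. The curvature bounds make up for this.

\begin{lemma}
\label{lemma:stability}
For all $T \geq 1$ and $\theta > 0$, there is $\eps = \eps(n,b,T,\theta) > 0$ such that, if $\nu$ is $\eps$-symmetric, then $\|Q_T(-w) - SQ_T(w)S\| \leq \theta$ for all $w \in \Sigma$.
\end{lemma}

\begin{proof}
Let $N$ be a large integer and $\delta := 2T/N$. Divide each side of the triangle $(o,y,z)$ into $N$ equal parts. This gives a closed chain $o = x_0, x_1, \dots, x_{3N} = o$ with steps of length at most $\delta$. Define $x'_0, \dots, x'_{3N}$ in the same way from the triangle $(o,sy,z)$, which is the one associated with $-w$.

On the two sides through $o$ we have $x'_k = sx_k$. Suppose that $x_k$ divides $[y,z]$ in the ratio $t : (1-t)$. Since $sz = z$, the CAT(0) inequality reads
\[
d(sx_k,x'_k)^2 \leq (1-t) \, d(sx_k,sy)^2 + t \, d(sx_k,sz)^2 - t(1-t) \, d(sy,sz)^2.
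\]
The right-hand side vanishes if one deletes the letter $s$. By \eqref{equation:symmetric}, it is therefore $O(T\eps)$, provided $\eps \leq 1/(T+1)$.

Let $(e^0_i)_{1 \leq i \leq n}$ be an orthonormal basis of $T_oX$ and set $e^{k+1}_i := P_{x_kx_{k+1}}e^k_i$, so that $e^{3N}_i = Q_T(w)e^0_i$. Define
\[
q^k_i := \exp_{x_k}(\delta e^k_i), \qquad q'^k_i := sq^k_i, \qquad f^k_i := \delta^{-1}\log_{x'_k}q'^k_i.
\]
Choose $\eps$ so small, in terms of $T$ and $N$, that the mutual distances of the points $x'_k, q'^k_i$ differ by at most $\delta^3$ from those of the points $x_k, q^k_i$. By \eqref{equation:gram}, the scalar products of logarithms of neighboring points then agree up to $O(\delta^4)$ in the two configurations. In particular,
\begin{equation}
\label{equation:orthonormal}
\langle f^k_i, f^k_j \rangle = \langle e^k_i, e^k_j \rangle + O(\delta^2).
\end{equation}
We now apply \eqref{equation:ladder} in both configurations:
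\[
\begin{split}
\delta^2 \langle P_{x'_kx'_{k+1}}f^k_i, f^{k+1}_j \rangle
& = \langle \log_{x'_{k+1}}q'^k_i - \log_{x'_{k+1}}x'_k, \ \log_{x'_{k+1}}q'^{k+1}_j \rangle + O(\delta^4) \\
& = \langle \log_{x_{k+1}}q^k_i - \log_{x_{k+1}}x_k, \ \log_{x_{k+1}}q^{k+1}_j \rangle + O(\delta^4) \\
& = \delta^2 \langle e^{k+1}_i, e^{k+1}_j \rangle + O(\delta^4).
\end{split}
\]
Together with \eqref{equation:orthonormal}, this shows that $P_{x'_kx'_{k+1}}f^k_i - f^{k+1}_i$ has scalar product $O(\delta^2)$ with each $f^{k+1}_j$. For small $\delta$ these vectors form an almost orthonormal basis, so
\[
|P_{x'_kx'_{k+1}}f^k_i - f^{k+1}_i| = O(\delta^2).
\]
Summing over the $3N$ steps gives $|Q_T(-w)f^0_i - f^{3N}_i| = O(T\delta)$. By the definition of $s$, we have $f^0_i = Se^0_i$ and $f^{3N}_i = SQ_T(w)e^0_i$. Hence $\|Q_T(-w)S - SQ_T(w)\| = O(T\delta)$, and it suffices to choose $N$ large enough.
\end{proof}

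The next proposition is the heart of the argument.

\begin{proposition}
\label{proposition:reflection}
Let $\theta := \min\{1,\theta_0/n\}$, with $\theta_0$ as in Lemma \ref{lemma:dense}. If
\begin{equation}
\label{equation:equivariance}
\forall w \in \Sigma, \qquad \|Q(-w) - SQ(w)S\| \leq \theta,
\end{equation}
then $H_\xi = \SO(\nu^\perp)$.
\end{proposition}

\begin{proof}
Set $u(w) := Q(w)\nu$. Since $\nu \perp w$ and $Q(w)w = -\nu$, this defines a continuous map $u : \Sigma \to \Sigma$. Applying \eqref{equation:equivariance} to $\nu$, and using $S\nu = \nu$ and $Su(w) = -u(w)$, we get
\[
|u(-w) + u(w)| \leq 1.
\]
It follows that $u$ is homotopic to the odd map $w \mapsto (u(w)-u(-w))/|u(w)-u(-w)|$. An odd map of a sphere to itself has odd degree by Borsuk's theorem \cite[Proposition 2B.6]{Hatcher-02}. Hence $u$ is \emph{surjective}.

Consider the ideal triangle $\xi, \eta(-w), \eta(w), \xi$. Its middle side passes through $o$, so $\tau_{\eta(-w)\eta(w)} = \Id$. The product of the maps $\tau$ around the triangle is therefore
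\[
h(w) := Q(w)Q(-w)^{-1}.
\]
By \eqref{equation:equivariance}, $h(w)$ is within $\theta$ of $Q(w)SQ(w)^{-1}S$. Since $S = -r_\nu$,
\[
Q(w)SQ(w)^{-1}S = r_{u(w)}r_\nu.
\]
For $w,w' \in \Sigma$, the element $h(w')^{-1}h(w)$ is the holonomy of the hexagon
\[
\xi, \ \eta(-w), \ \eta(w), \ \xi, \ \eta(w'), \ \eta(-w'), \ \xi,
\]
so it belongs to $H_\xi$. These elements form a connected set containing the identity, hence they lie in the identity component $H_\xi^0$. As $r_\nu$ commutes with $r_{u(w)}$ and $r_{u(w')}$,
\[
\|h(w')^{-1}h(w) - r_{u(w')}r_{u(w)}\| \leq 2\theta.
\]
Every element of $\SO(\nu^\perp)$ is a product of at most $(n-1)/2$ pairs of reflections, and $u$ is surjective. So $H^0_\xi$ is $(n-1)\theta$-dense, and Lemma \ref{lemma:dense} concludes the proof.
\end{proof}

\subsection{Cusps}
\label{ssection:cusps}

We turn to part (b). Let $\Lambda \simeq \Z^{n-1}$ be a subgroup of $\pi_1(M)$, acting freely and properly on $X$. It contains no loxodromic element, for otherwise it would preserve the axis of that element and be virtually cyclic. So its non-trivial elements are commuting parabolic isometries. They have a common fixed point $\xi \in \partial X$ and preserve $\beta := \beta_\xi$.

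By \cite{Heintze-ImHof-77}, $\beta$ is of class $C^2$, $|\nabla\beta| = 1$, and the eigenvalues of $\Hess\beta$ on $(\nabla\beta)^\perp$ lie in $[-b,-1]$. In particular $\beta$ is concave. Its gradient flow $\psi_t$ commutes with $\Lambda$ and, for $t \geq 0$, multiplies the lengths of curves in horospheres by at most $e^{-t}$. Let $c$ be a gradient line, parametrized so that $\beta(c(t)) = t$.

The horosphere $\{\beta = 0\}$ is homeomorphic to $\R^{n-1}$. Its quotient by $\Lambda$ is an aspherical $(n-1)$-manifold whose top homology is $H_{n-1}(\Z^{n-1};\Z/2) \neq 0$, so this quotient is compact. Hence there is $D > 0$ with the following property. For every $p \in X$ with $\beta(p) \geq 0$, we can choose $\lambda_p \in \Lambda$ such that
\begin{equation}
\label{equation:density}
d\big(p, \lambda_p \, c(\beta(p))\big) \leq De^{-\beta(p)}.
\end{equation}
We take $\lambda_p = 1$ when $p$ lies on $c$, and define
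\[
\sigma(p) := \lambda_p^{-1} c(\beta(p)).
\]
The map $\sigma$ need not be continuous, and it fixes the ray $c([0,\infty))$ pointwise. We will show that, near $o_j := c(j)$ with $j$ large, it is close to the half-turn about $\nu_j := \dot{c}(j)$. Below, $o(1)$ denotes a quantity tending to $0$ as $j \to \infty$, uniformly in the points considered.

\begin{lemma}
\label{lemma:isometry}
Fix $\rho > 0$. For $p,q \in B(o_j,\rho)$, one has $d(\sigma p,\sigma q) = d(p,q) + o(1)$.
\end{lemma}

\begin{proof}
\emph{Step 1:} We compare the two diagonals of a small quadrilateral. Let $0 < \delta \leq 1$, and suppose that $\beta(p) = \beta(p')$, $a := d(p,p') \leq 2\delta$ and $|h| \leq \delta$. Taylor's formula for $\beta$ along $[p',p]$ gives $\langle \log_{p'}p, \nabla\beta \rangle = O(a^2)$. Since $\log_{p'}(\psi_hp') = h\nabla\beta$, \eqref{equation:gram} yields $d(p,\psi_hp')^2 = a^2 + h^2 + O(\delta^3)$. The right-hand side is symmetric in $p$ and $p'$, so
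\begin{equation}
\label{equation:diagonals}
d(p',\psi_hp)^2 = d(p,\psi_hp')^2 + O(\delta^3).
\end{equation}

\emph{Step 2:} Fix $L > 0$. Let $\lambda,\mu \in \Lambda$ and $t,t' \geq j-\rho$ be such that $l := d(\lambda c(t),\mu c(t')) \leq L$. We claim that
\begin{equation}
\label{equation:one-sided}
d(\lambda^{-1}c(t),\mu^{-1}c(t')) \leq l + o(1).
\end{equation}
Divide the segment $[\lambda c(t),\mu c(t')]$ into $N$ equal parts. By concavity, it lies in $\{\beta \geq j-\rho\}$. By \eqref{equation:density}, we can replace the division points by points $\lambda_kc(t_k)$, $0 \leq k \leq N$, with $(\lambda_0,t_0) = (\lambda,t)$, $(\lambda_N,t_N) = (\mu,t')$ and
\[
d(\lambda_kc(t_k),\lambda_{k+1}c(t_{k+1})) \leq \delta := l/N + 2De^{\rho-j}.
\]
For $N$ and $j$ large, $\delta \leq 1$. Since $\Lambda$ is \emph{abelian}, applying the isometry $\lambda_k\lambda_{k+1}$ gives
\[
d(\lambda_k^{-1}c(t_k),\lambda_{k+1}^{-1}c(t_{k+1})) = d(\lambda_{k+1}c(t_k),\lambda_kc(t_{k+1})).
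\]
The last two displays involve the two diagonals of the same quadrilateral. Indeed, take $p = \lambda_kc(t_k)$, $p' = \lambda_{k+1}c(t_k)$ and $h = t_{k+1}-t_k$. Then $|h| \leq \delta$ and $d(p,p') \leq 2\delta$, so \eqref{equation:diagonals} bounds the last distance by $\delta(1+C\delta)$. Summing over $k$,
\[
d(\lambda^{-1}c(t),\mu^{-1}c(t')) \leq (l + 2NDe^{\rho-j})\left(1 + CL/N + 2CDe^{\rho-j}\right).
\]
Letting $j \to \infty$ and then $N \to \infty$ proves \eqref{equation:one-sided}.

Finally, \eqref{equation:one-sided} applied to $(\lambda^{-1},\mu^{-1})$, with $L+1$ in place of $L$, gives the reverse inequality. The lemma now follows from \eqref{equation:density}.
\end{proof}

\begin{lemma}
\label{lemma:displacement}
Let $0 < r \leq 1$, let $w \in T_{o_j}X$ be a unit vector orthogonal to $\nu_j$, and let $p := \exp_{o_j}(rw)$. Then $d(p,\sigma p) \geq 2r - Cr^2 - o(1)$.
\end{lemma}

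\begin{proof}
Write $\lambda := \lambda_p$, $x := c(\beta(p))$ and $a := d(x,\lambda x)$. Since $\beta(p) = j + O(r^2)$, \eqref{equation:density} gives
\[
a = r + O(r^2) + o(1), \qquad d(p,\sigma p) = d(\lambda x,\lambda^{-1}x) + o(1) = d(x,\lambda^2x) + o(1).
\]
Let $y$ be the midpoint of $[x,\lambda x]$. Then $\lambda y$ is the midpoint of $[\lambda x,\lambda^2x]$, so $d(x,\lambda^2x) \geq 2d(y,\lambda y)$ by convexity. Moreover $\beta(y) = \beta(x) + O(a^2)$. By \eqref{equation:density}, $y$ is therefore within $O(a^2) + o(1)$ of $\mu x$ for some $\mu \in \Lambda$. By commutativity, $d(\mu x,\lambda\mu x) = a$. Hence $d(y,\lambda y) \geq a - Ca^2 - o(1)$, which proves the lemma.
\end{proof}

\begin{proposition}
\label{proposition:cusp}
For every $\eps > 0$, the vector $\nu_j$ is $\eps$-symmetric for some $j$.
\end{proposition}

\begin{proof}
Identify $T_{o_j}X$ isometrically with $\R^n$ in such a way that $\nu_j$ becomes a fixed vector $\nu$. Set
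\[
d_j(\mathbf{a},\mathbf{a}') := d(\exp_{o_j}\mathbf{a},\exp_{o_j}\mathbf{a}'), \qquad \sigma_j := \log_{o_j} \circ \, \sigma \circ \exp_{o_j},
\]
the latter being defined on the ball of radius $j$. By \eqref{equation:rauch}, a subsequence of $(d_j)$ converges locally uniformly to a distance $d_\infty$ on $\R^n$. This distance satisfies the bounds \eqref{equation:rauch} and agrees with the Euclidean distance on each line through $0$.

We have $\sigma_j(0) = 0$. By \eqref{equation:rauch} and Lemma \ref{lemma:isometry}, on each ball the maps $\sigma_j$ are uniformly Lipschitz up to an additive error $o(1)$. A diagonal extraction thus gives a further subsequence converging locally uniformly to a map $\sigma_\infty$. It preserves $d_\infty$ and fixes $\R\nu$ pointwise.

We claim that $\sigma_\infty = S$. For $\mathbf{a} \in \R^n$ and $0 < t < 1$, we have
\[
|\sigma_\infty(\mathbf{a})| = |\mathbf{a}|, \qquad |\sigma_\infty(t\mathbf{a})| = t|\mathbf{a}|, \qquad |\sigma_\infty(\mathbf{a}) - \sigma_\infty(t\mathbf{a})| \leq d_\infty(\mathbf{a},t\mathbf{a}) = (1-t)|\mathbf{a}|.
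\]
This forces $\sigma_\infty(t\mathbf{a}) = t\sigma_\infty(\mathbf{a})$. By \eqref{equation:rauch}, $d_\infty(t\mathbf{a},t\mathbf{a}')/t \to |\mathbf{a}-\mathbf{a}'|$ as $t \to 0$. Hence $\sigma_\infty$ preserves Euclidean distances, and it is an orthogonal map fixing $\nu$. For a unit vector $w \perp \nu$, Lemma \ref{lemma:displacement} gives $d_\infty(rw,r\sigma_\infty(w)) \geq 2r - Cr^2$. Dividing by $r$ and letting $r \to 0$, we get $|w - \sigma_\infty(w)| \geq 2$. So $\sigma_\infty(w) = -w$, as claimed.

Thus $d_\infty$ is $S$-invariant. Along our subsequence, $d_j(S\mathbf{a},S\mathbf{a}') - d_j(\mathbf{a},\mathbf{a}')$ tends to $0$ uniformly on the ball of radius $1/\eps$. This is \eqref{equation:symmetric} for large $j$.
\end{proof}

\subsection{Ergodicity and mixing}
\label{ssection:mixing}

It remains to prove part (c). We first add the periods to the transitivity group.

\begin{lemma}
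\label{lemma:periods}
If $H = \SO(n-1)$, then $G_\xi$ is dense in $\R \times \SO(v_\xi^\perp)$ for every $\xi \in \partial X$.
\end{lemma}

\begin{proof}
The commutator of $(t,h)$ and $(t',h')$ is $(0,[h,h'])$. The group $\SO(n-1)$ is perfect because $n \geq 4$, so the closure of $G_\xi$ contains $\{0\} \times \SO(v_\xi^\perp)$. It now suffices to show that every real number is a period. Consider quadrilaterals with $\xi_0 = \xi, \xi_2, \xi_3$ fixed and distinct. The period is a continuous function of $\xi_1$ in the connected set $\partial X \setminus \{\xi_0,\xi_2\}$. It tends to $-\infty$ as $\xi_1 \to \xi_0$, and to $+\infty$ as $\xi_1 \to \xi_2$.
\end{proof}

Next we introduce two systems of coordinates on $FX$. Let $F^\pm_\xi$ be the set of oriented orthonormal frames at $o$ with first vector $\pm v_\xi$. The group $\SO(v_\xi^\perp)$ acts simply transitively on it. Let $e$ be a frame at $x$ whose first vector is tangent to the geodesic from $\eta$ to $\xi$. Set
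\[
(s^+,k^+) := (\beta_\xi(x), P^\xi_{xo}e) \in \R \times F^+_\xi, \qquad (s^-,k^-) := (\beta_\eta(x), P^\eta_{xo}e) \in \R \times F^-_\eta.
\]
Each of the quadruples $(\eta,\xi,s^\pm,k^\pm)$ determines $e$. They are related by
\[
(s^+,k^+) = T_{\eta\xi}(s^-,k^-), \qquad \text{where } T_{\eta\xi}(s,k) := (\ell(\eta,\xi) - s, \ \tau_{\eta\xi}k).
\]
The same formula defines $T_{\xi\eta} = T_{\eta\xi}^{-1}$. Composing these maps around an even polygon gives $(s,k) \mapsto (s+t,hk)$, with $(t,h)$ as in \eqref{equation:polygon}.

Suppose that two frames $e,e'$ have the same coordinates $(\xi,s^+,k^+)$. The footpoints $x_t,x'_t$ of $\Phi_te$ and $\Phi_te'$ satisfy $d(x_t,x'_t) \to 0$ as $t \to +\infty$, and $\Phi_te' = P^\xi_{x_tx'_t}\Phi_te$. By \eqref{equation:estimates}, the two orbits are forward asymptotic for the Sasaki metric. Likewise, frames with the same coordinates $(\eta,s^-,k^-)$ are backward asymptotic.

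\begin{proposition}
\label{proposition:mixing}
If $H = \SO(n-1)$ and $m$ is a quasi-product probability measure, then the frame flow is mixing with respect to $m^F$.
\end{proposition}

\begin{proof}
Let $f$ be a bounded measurable function on $FM$, and let $U$ be a weak limit in $L^2(m^F)$ of $f \circ \Phi_{t_j}$, where $t_j \to +\infty$. Then $U$ is bounded and has the same integral as $f$. It suffices to show that $U$ is constant.

Lift $U$ to $FX$. In either system of coordinates, the lift of $m^F$ is equivalent to $\mu_- \otimes \mu_+ \otimes \dd s \otimes \dd k$ on $\{\eta \neq \xi\}$. By Lemma \ref{lemma:hopf} in the Appendix, outside a null set $U$ takes equal values at forward asymptotic frames, and also at backward asymptotic frames. Averaging over $\eta$, respectively over $\xi$, we obtain bounded measurable functions $U^\pm$ such that
\[
U = U^+_\xi(s^+,k^+) = U^-_\eta(s^-,k^-)
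\]
almost everywhere. By Fubini's theorem, for $\mu_- \otimes \mu_+$-almost every pair $\eta \neq \xi$,
\begin{equation}
\label{equation:edge}
U^+_\xi \circ T_{\eta\xi} = U^-_\eta \quad \text{in } L^\infty(\R \times F^-_\eta).
\end{equation}

Give the even vertices of a polygon the measure $\mu_+$, and the odd vertices the measure $\mu_-$. By Fubini's theorem again, for $\mu_+$-almost every $\xi$ and every $k \geq 1$, almost every $2k$-gon based at $\xi$ has all its sides satisfying \eqref{equation:edge}. For such a polygon, $U^+_\xi \in L^\infty(\R \times F^+_\xi)$ is invariant under the associated element $(t,h)$. These polygons are dense among all $2k$-gons based at $\xi$, since $\mu_\pm$ have full support. The element $(t,h)$ depends continuously on the polygon, and the stabilizer of $U^+_\xi$ is closed because translations act continuously in the weak-$*$ topology. So this stabilizer contains the closure of $G_\xi$.

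By Lemma \ref{lemma:periods}, $U^+_\xi$ is then almost everywhere equal to a constant $c^+(\xi)$. By \eqref{equation:edge}, $U^-_\eta$ is a constant $c^-(\eta)$, and $c^+(\xi) = c^-(\eta)$ for almost every $\eta \neq \xi$. Since $\mu_-(\partial X \setminus \{\xi,\xi'\}) > 0$ for all $\xi,\xi'$, the function $c^+$ is almost everywhere constant, and so is $U$.
\end{proof}

We can now assemble the pieces.

\begin{proof}[Proof of Theorem \ref{theorem:precise}]
Let $\theta$ be as in Proposition \ref{proposition:reflection}, and choose $T \geq 1$ with $8\kappa e^{-T} \leq \theta/2$. Let $\eps$ be given by Lemma \ref{lemma:stability} for $T$ and $\theta/2$. It depends only on $n$ and $b$. If $\nu$ is $\eps$-symmetric, Lemmas \ref{lemma:finite} and \ref{lemma:stability} give \eqref{equation:equivariance}, and Proposition \ref{proposition:reflection} yields (a). Parts (b) and (c) are Propositions \ref{proposition:cusp} and \ref{proposition:mixing}.
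\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
By parts (a) and (b) of Theorem \ref{theorem:precise}, $H = \SO(n-1)$. We use the following result of Paulin, Pollicott and Schapira \cite[Theorem 7.2]{PPS-15}. If the curvature is negatively pinched with bounded derivatives, and the geodesic flow is conservative for the Liouville measure, then that measure is proportional to the Gibbs measure of the unstable Jacobian potential. Conservativity holds here because the volume is finite. A Gibbs measure is by construction equivalent to a product $\mu_- \otimes \mu_+ \otimes \dd t$, and the $\mu_\pm$ have full support because the Liouville measure does. So the normalized Liouville measure is a quasi-product. By part (c), the frame flow is mixing, hence ergodic.
\end{proof}

\appendix

\section{The Hopf argument for weak limits}

The following lemma is due to Babillot \cite{Babillot-02} and, in this generality, to Coud\`ene \cite{Coudene-07}. We recall its short proof.

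Let $(\Phi_t)_{t \in \R}$ be a continuous flow on a separable metric space, preserving a Borel probability measure. Let $\mc{I}^s$ be the space of $L^2$ functions which, on some set of full measure, take equal values at any two points $e,e'$ with $d(\Phi_te,\Phi_te') \to 0$ as $t \to +\infty$. Define $\mc{I}^u$ in the same way with $t \to -\infty$. Both are closed flow-invariant subspaces of $L^2$.

\begin{lemma}
\label{lemma:hopf}
If $f \in L^2$, $t_j \to +\infty$ and $f \circ \Phi_{t_j}$ converges weakly to $U$, then $U \in \mc{I}^s \cap \mc{I}^u$.
\end{lemma}

\begin{proof}
Suppose first that $f$ is bounded and Lipschitz. By the Banach--Saks theorem, after extraction, the averages $A_N := \frac{1}{N}\sum_{j=1}^N f \circ \Phi_{t_j}$ converge to $U$ in $L^2$, hence almost everywhere along a subsequence. If $e$ and $e'$ are forward asymptotic, then $A_N(e) - A_N(e') \to 0$. So $U \in \mc{I}^s$. Bounded Lipschitz functions are dense in $L^2$ and $\mc{I}^s$ is closed, so the same holds for every $f \in L^2$. Reversing time, all weak limits as $t \to -\infty$ lie in $\mc{I}^u$.

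Now write $f = f_1 + f_2$ with $f_1 \in \mc{I}^u$ and $f_2 \perp \mc{I}^u$. For any $\chi \in L^2$, the previous paragraph shows that $\langle f_2 \circ \Phi_t,\chi \rangle = \langle f_2,\chi \circ \Phi_{-t} \rangle \to 0$ as $t \to +\infty$. Hence $U$ is the weak limit of the functions $f_1 \circ \Phi_{t_j} \in \mc{I}^u$, and $U \in \mc{I}^u$.
\end{proof}

\end{document}
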